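\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=25mm, right=25mm, bottom=30mm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{question}[theorem]{Question}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\Large\textbf{THE COP NUMBER IS HARD TO APPROXIMATE}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The cop number of a graph is the least number of cops who can catch a robber on it. Computing it exactly is EXPTIME-complete, but approximating it was only known to be hard up to a factor of order $\log n$, where $n$ is the number of vertices.

We show that, for every $\eps>0$, it is EXPTIME-hard to approximate the cop number within a factor of $n^{1/2-\eps}$. We also show, with no complexity assumption, that no deterministic polynomial-time algorithm achieves a factor of $o(\sqrt n/\log^3 n)$, and that for fixed $k$ it takes time $n^{\Omega(k)}$ to tell cop number at most $k$ from cop number at least $n^{1/2-\eps}$. All of this holds for graphs of diameter two. For these a factor of $\sqrt{2n}$ is achievable, so the exponent $1/2$ is best possible. Meyniel's conjecture would make it best possible for all graphs.

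Our starting point is a layered construction of Ivan, Leader and Walters, in which we replace a path by an automaton. The same construction disproves a conjecture of Wagner on teleporting cops. We end with some questions.
\end{abstract}

\section{Introduction}

In the game of cops and robbers, a team of cops pursues one robber around a finite connected graph $G$. The cops are placed on vertices first, after which the robber selects his vertex. The two sides then take turns, starting with the cops, and in a turn every member of the side may either cross an edge or stay put. Both sides see everything, and the cops win if one of them ever shares a vertex with the robber. The least number of cops who can force a win is the \textit{cop number} $c(G)$. The game with one cop is due to Nowakowski and Winkler \cite{NW} and Quilliot \cite{Q}, and the cop number to Aigner and Fromme \cite{AF}.

How hard is it to find the cop number? If $G$ has $n$ vertices, then one can decide whether $c(G)\le k$ in time $n^{O(k)}$ by examining all positions of the game (see Petr, Portier and Versteegen \cite{PPV}). Goldstein and Reingold \cite{GR} conjectured that the problem is EXPTIME-complete when $k$ is part of the input. Fomin, Golovach, Kratochv\'il, Nisse and Suchan \cite{FGKNS} proved NP-hardness, Mamino \cite{M} proved PSPACE-hardness, and finally Kinnersley \cite{K1} proved the conjecture. For fixed $k$, Brandt, Pettie and Uitto \cite{BPU} showed that time $n^{k-o(1)}$ is needed if the Strong Exponential Time Hypothesis holds.

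What if we only want a rough estimate? We say that an algorithm \textit{approximates the cop number within a factor of $\rho(n)$} if it always returns a number between $c(G)$ and $\rho(n)c(G)$. Fomin et al.\ \cite{FGKNS} showed that some factor of order $\log n$ is NP-hard to achieve, and asked whether a factor of $n^{1-\eps}$ is possible in polynomial time. As far as we know, their lower bound has not been improved. The reductions for the stronger hardness results are of little help here, as they rely on the cops having nobody to spare.

In the other direction, any upper bound on the cop number is an approximation algorithm: one ignores the graph and returns the bound. Meyniel's conjecture asserts that $c(G)=O(\sqrt n)$. Erde \cite{E} recently proved that $c(G)=O(n^{3/4}\log n)$, and reports that Geneson found essentially the same bound independently. So a factor of $n^{1-\eps}$ is indeed possible. For graphs of diameter two, Lu and Peng \cite{LP} proved Meyniel's conjecture, and Wagner \cite{W} improved their bound to $c(G)\le\sqrt{2n}$. This leaves the whole range between $\log n$ and a power of $n$. In particular, it was not known whether an efficient algorithm can do substantially better by looking at the graph.

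Our main aim is to show that, for diameter two, it cannot. We prove that it is EXPTIME-hard to distinguish graphs of diameter two with $c(G)\le n^\eps$ from those with $c(G)\ge n^{1/2-\eps}$ (Theorem~\ref{t:exptime}). We also prove, with no complexity assumption, that no deterministic polynomial-time algorithm approximates their cop number within a factor of $o(\sqrt n/\log^3n)$ (Theorem~\ref{t:ratio}). This determines the best approximation factor for diameter two up to a factor of order $\log^3 n$. For general graphs we raise the lower bound from $\log n$ to $n^{1/2-o(1)}$. We do not improve Erde's upper bound, but Meyniel's conjecture would imply that our exponent is the right one.

The difficulty persists when the cop number is bounded. For every large fixed $k$, it takes deterministic time $n^{\Omega(k)}$ to distinguish $c(G)\le k$ from $c(G)\ge n^{1/2-\eps}$ (Theorem~\ref{t:fixed}). The exponent is smaller than that in \cite{BPU}, but the bound is unconditional and survives this large gap.

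Our method comes from work of Ivan, Leader and Walters \cite{ILW} on infinite graphs. Given a graph $H$, they form a graph $H*P_n$ by stacking copies of $H$ along a path and making the top copy complete. A cop can go to the top, step directly above the robber, and then walk down the path while copying the robber's moves. If the robber wins on $H$, then the cop cannot avoid this trip to the top, and they exploit the time that it takes. They also make use of a gadget that acts as a one-way valve, through which the cop can drive the robber in one direction only.

We replace the path by an automaton, and label the edges of $H$ with letters. The top layer then doubles as a valve: a cop there forces the robber to keep moving forwards, and so to spell out a word. Any other cop can descend only along transitions that match this word. The point is that extra cops gain no other way down, as long as there are not enough of them to win on $H$ itself. Thus the cop number is governed by a game played with tokens on the automaton, in which large gaps are much easier to arrange.

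Some other ingredients also have precedents. Mamino \cite{M} used a graph of large cop number to make certain edges harmless to the robber, and Kinnersley \cite{K2} simulated directed graphs by undirected ones. Our token game is a relative of the population game of Bertrand, Dewaskar, Genest, Gimbert and Godbole \cite{BDGGG} and of the width game of Kuperberg and Majumdar \cite{KM}. From \cite{BDGGG} we borrow the device of obeying one token while those who disagree wait for a restart. Unconditional time bounds for games with a fixed number of pieces go back to Adachi, Iwata and Kasai \cite{AIK}.

The paper is arranged as follows. In Section~2 we construct our graph and relate its cop number to the token game. As a first application, we disprove a conjecture of Wagner \cite{W} about teleporting cops. In Section~3 we build a clock, and use it to show that a great many extra cops may still be very slow. Section~4 contains the automaton that simulates a computation, and in Section~5 we deduce the hardness results. Section~6 lists some open problems.

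The book of Bonato and Nowakowski \cite{BN} is a general reference for the game. An \textit{oriented graph} is a directed graph with no loops and no two opposite arcs. For vertices $x$ and $y$ of an oriented graph, $x\sim y$ means that $x=y$, $x\to y$ or $y\to x$. Algorithms are deterministic multitape Turing machines, and graphs are given by their adjacency matrices. Our theorems are unchanged in any model that such machines simulate with polynomial overhead.

\section{The graph $H*A$ and a first application}

For us, an \textit{automaton} $A$ consists of a finite non-empty alphabet $\Sigma$, a finite set $S$ of states including two distinct states $\top$ and $\bot$, and a set of transitions $s\xrightarrow{a}t$, where $s,t\in S$ and $a\in\Sigma$. We always require that
\[
s\xrightarrow{a}\top\qquad\text{and}\qquad\bot\xrightarrow{a}s
\]
are transitions, for every $s$ and $a$. We call these the \textit{standard} transitions.

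The \textit{token game} on $A$ is a game of perfect information between a player called Speaker and a team of tokens, which all start on $\top$. In each round Speaker names a letter $a$, and then each token moves along a transition labelled $a$. The game stops, with a win for the tokens, as soon as one of them arrives at $\bot$. Until then we say that Speaker \textit{survives}. We write $\tau(A)$ for the least number of tokens that can force a win, with $\tau(A)=\infty$ if there is no such number. Note that a token may always wait on $\top$, or give up and return there.

We first need a graph on which the robber can spell any word he likes while avoiding many cops. The counting argument below is that of Aigner and Fromme \cite{AF}. Similar Cayley graphs were used by Bradshaw, Hosseini and Turcotte \cite{BHT}.

\begin{lemma}\label{l:base}
Let $\Sigma$ be an alphabet and $M$ a positive integer. There is an oriented graph $H$ on $\nu$ vertices, where $M^2|\Sigma|^2\le\nu\le111M^2|\Sigma|^2$, with each arc labelled by a letter of $\Sigma$, such that:
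\begin{enumerate}
\item Any two vertices, distinct or not, have a common out-neighbour.
\item For every set $X$ of at most $M$ vertices, there is a vertex $u$ with $u\not\sim x$ for all $x\in X$.
\item For every set $X$ of at most $M$ vertices, every vertex $u\notin X$ and every letter $a$, there is an arc $u\to v$ labelled $a$ with $v\not\sim x$ for all $x\in X$.
\end{enumerate}
Moreover, $H$ can be constructed in time polynomial in $\nu$.
\end{lemma}
\begin{proof}
By Bertrand's postulate there is a prime $p$ with $5M|\Sigma|\le p\le10M|\Sigma|$. Let $\nu=p^2+p+1$. By a theorem of Singer \cite{S}, there is a set $D\subset\mathbb Z_\nu$ of size $p+1$ such that every non-zero residue equals $d-d'$ for exactly one ordered pair $(d,d')$ from $D$. Explicitly, if $g$ generates the multiplicative group of $\mathbb F_{p^3}$, we may take the residues $i$ for which $g^i$ lies in the $\mathbb F_p$-span of $1$ and $g$. So $D$ can be found by exhaustive search in time polynomial in $p$.

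Since $|D+D|\le(p+1)(p+2)/2<\nu$ and $\nu$ is odd, there is a residue $z$ with $2z\notin D+D$. Replacing $D$ by $D-z$, we may assume that $0\notin D+D$. Then the arcs $u\to u+d$, for $u\in\mathbb Z_\nu$ and $d\in D$, form an oriented graph $H$. We share out the elements of $D$ among the letters so that each letter receives at least $5M$ of them, and we label $u\to u+d$ with the letter that received $d$.

The first property holds because every residue is a difference of two elements of $D$. The second holds because each $x$ satisfies $u\sim x$ for at most $2p+3$ vertices $u$, and $M(2p+3)\le p(2p+3)/5<\nu$.

For the third, fix $x\ne u$, and let us count the $d\in D$ with $u+d\sim x$. At most one has $u+d=x$. If $x\to u+d$, then $d-d'=x-u$ for some $d'\in D$, and this determines $d$. If $u+d\to x$, then $d+d'=x-u$ for some $d'\in D$. This has at most two solutions $d$: if also $e+e'=x-u$ with $e,e'\in D$ and $e\ne d$, then $d-e=e'-d'\ne0$, which forces $e=d'$. Hence $X$ excludes at most $4M$ of the arcs leaving $u$, while at least $5M$ of these arcs are labelled $a$.
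\end{proof}

Now let $A$ be an automaton, and let $H$ be given by Lemma~\ref{l:base} for the alphabet of $A$ and some $M$. We define $H*A$ to be the undirected graph on $V(H)\times S$ with the following edges.
\begin{enumerate}
\item[(a)] We join $(u,s)$ to $(v,t)$ whenever $u\to v$ is an arc of $H$, with label $a$ say, and $s\xrightarrow{a}t$ is a transition of $A$.
\item[(b)] We join $(u,\top)$ to $(v,\top)$ for all $u\ne v$.
\item[(c)] We join $(u,\top)$ to $(u,s)$ for all $u$ and all $s\ne\top$.
\end{enumerate}
We call $V(H)\times\{\top\}$ the \textit{top layer}, and $\{u\}\times S$ the \textit{column} of $u$. A move from $(u,s)$ to $(v,t)$ as in (a), in the direction of the arc, is a \textit{forward move}.

This graph has diameter two. Indeed, if $v$ is a common out-neighbour of $u$ and $u'$, then the standard transitions make $(v,\top)$ adjacent to every vertex in the columns of $u$ and $u'$. The graph is not complete, by the second property of $H$.

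The next lemma says that the top layer acts as a valve.

\begin{lemma}\label{l:valve}
Suppose that it is the robber's turn in $H*A$, that he is at $(u,s)$ with $s\ne\top$, and that there is a cop at $(u,\top)$. Unless the robber makes a forward move to a vertex outside the top layer, he ends his turn on or next to this cop. If there is also a cop at $(u,s')$, where $s'$ has a transition to every state on every letter, then the robber ends his turn on or next to a cop whatever he does.
\end{lemma}
\begin{proof}
If the robber stays put, then he is next to $(u,\top)$ by (c). If he enters the top layer, then he is on or next to $(u,\top)$ by (b). Any other move that is not forward takes him to some $(v,t)$ with $v\to u$. This vertex is adjacent to $(u,\top)$ by (a), as $t$ has a transition to $\top$ on every letter. Finally, the end of any forward move is adjacent to $(u,s')$ by (a).
\end{proof}

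We can now transfer strategies from the automaton to the graph.

\begin{theorem}\label{t:transfer}
Let $A$, $M$ and $H$ be as above, and let $G=H*A$.
\begin{enumerate}
\item We have $c(G)\le\tau(A)+1$.
\item If Speaker can survive for $T$ rounds against $M$ tokens, then the robber can survive the first $T+1$ turns of $M$ cops. If Speaker can survive forever against $M$ tokens, then $c(G)>M$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that $k$ tokens win on $A$. We take one cop for each token and one further cop, the \textit{chaser}, and start them all in the top layer. If the robber starts there too, he is caught at once. Otherwise the cops all move to the top of his column.

The cops maintain the following situation. On the robber's turn he is outside the top layer, in the column of $u$ say. The chaser is at $(u,\top)$, and the $i$th cop is at $(u,s_i)$, where $s_i$ is the position of the $i$th token in an imagined token game. By Lemma~\ref{l:valve}, the robber is caught unless he makes a forward move and stays outside the top layer. Say that he uses the arc $u\to v$, with label $a$. The cops imagine that Speaker has named $a$. If the winning strategy moves the $i$th token to $t_i$, then the $i$th cop moves to $(v,t_i)$, which is possible by (a). The chaser moves to $(v,\top)$, and the situation is restored.

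Eventually some token arrives at $\bot$. The second part of Lemma~\ref{l:valve}, with $s'=\bot$, then shows that the robber is caught. This proves the first assertion.

For the second, the robber stays in $V(H)\times\{\bot\}$ and imagines a token game with one token for each cop. After each turn of the cops he reads off the positions of the tokens as follows. If he is at $(u,\bot)$, then a cop at $(u,s)$ has his token on $s$, and a cop in any other column has his token on $\top$. Thus the cops have caught him exactly when some token is on $\bot$.

By the second property of $H$, the robber can start at a vertex $(u,\bot)$ such that no cop starts in the column of any $x\sim u$. On their first turn the cops can enter the column of $u$ only by edges of type (b). So after this turn all tokens are on $\top$, as they should be.

Now suppose that the robber is at $(u,\bot)$ and is to move. Let $a$ be the letter that Speaker's strategy prescribes, and let $X$ be the set of those $x\ne u$ whose column contains a cop. The robber chooses an arc $u\to v$ as in the third property of $H$, and moves to $(v,\bot)$. This is an edge of $G$, and there is no cop in the column of $v$.

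We must check that, whatever the cops do next, each token moves along a transition labelled $a$. This is clear for a token whose new position is $\top$. So consider a cop who arrives at $(v,t)$ with $t\ne\top$. He has changed column, and not by an edge of type (b), so he has used an edge of type (a). Hence he came from some $(x,s)$ with $x\sim v$, and by the choice of $v$ we have $x=u$. As $H$ is oriented, there is no arc $v\to u$, so this edge comes from the arc $u\to v$ and a transition $s\xrightarrow{a}t$. His token has therefore moved along this transition.

It follows that the imagined game is a legal play in which Speaker follows his strategy. The robber is free for as long as Speaker survives.
\end{proof}

Here is a quick illustration. Wagner \cite{W} considered \textit{teleporting} cops, who in their turn may jump to any vertices other than the robber's. The robber loses if he ends his turn in the neighbourhood of a cop. Writing $c_T(G)$ for the number of such cops needed, Wagner conjectured that $c_T(G)=c(G)$ whenever $G$ has diameter two. In fact the two can be almost as far apart as his bound $c(G)\le\sqrt{2n}$ allows.

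\begin{theorem}\label{t:teleport}
For infinitely many $n$ there is an $n$-vertex graph $G$ of diameter two with $c_T(G)\le2$ and $c(G)>\sqrt n/19$.
\end{theorem}
\begin{proof}
Let $A$ have one letter and three states $\top$, $\bot$ and $\bot'$. Besides the standard transitions, it has a transition from $\bot'$ to every state. No token can ever leave $\top$. So, for any $M$, Theorem~\ref{t:transfer} shows that $G=H*A$ has $c(G)>M$, while $n\le333M^2$.

If the robber is in the top layer, two teleporting cops force him out by jumping to two other vertices of that layer. Once he is at $(u,s)$ with $s\ne\top$, they jump to the other two vertices of his column, and win by Lemma~\ref{l:valve}.
\end{proof}

\section{Extra cops may still be slow}

In this section we describe a part of an automaton that allows a few tokens to impose a deadline on Speaker, which no number of tokens can bring forward.

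Fix integers $k\ge1$ and $N\ge2$, and suppose that each letter has a \textit{rank} in $\{1,\ldots,k+1\}$. The \textit{clock} has states $(j,i)$, for $1\le j\le k$ and $0\le i<N$. On every letter there is a transition from $\top$ to each $(j,0)$. From $(j,i)$ there is a transition
\begin{itemize}
\item to $(j,i)$, on a letter of rank less than $j$;
\item to $(j,0)$, on a letter of rank greater than $j$;
\item to $(j,i+1)$, on a letter of rank $j$, where $(j,N)$ is to be read as $\bot$.
\end{itemize}
Apart from standard transitions, no other transition will enter or leave a clock state.

The \textit{ruler sequence} $r_0,r_1,\ldots$ is defined by
\[
r_i=1+\max\{j:0\le j\le k\text{ and }N^j\text{ divides }i\}.
\]
Thus $r_i=k+1$ exactly when $i$ is a multiple of $N^k$.

\begin{lemma}\label{l:clock}
Consider the token game on an automaton that contains the clock.
\begin{enumerate}
\item A team of $k$ tokens can ensure that either one of them reaches $\bot$ or, after the first round, every $N^k$ consecutive letters include one of rank $k+1$.
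\item If the ranks of Speaker's letters are consecutive terms of the ruler sequence, then no token arrives at $\bot$ from a clock state.
\end{enumerate}
\end{lemma}
\begin{proof}
The $j$th token goes to $(j,0)$ in the first round, and then follows the clock transitions. Suppose that none of them reaches $\bot$. We show by induction on $j\le k$ that, after the first round, any stretch of letters of rank at most $j$ has length at most $N^j-1$. This is trivial for $j=0$. For $j\ge1$ the stretch has at most $N-1$ letters of rank $j$, as otherwise the $j$th token would reach $\bot$. These cut it into at most $N$ stretches of rank at most $j-1$. So its length is at most $N-1+N(N^{j-1}-1)=N^j-1$. The case $j=k$ is the first assertion.

A token can arrive at $\bot$ from $(j,N-1)$ only after a stretch containing $N$ letters of rank $j$ and none of greater rank. But $r_i\ge j$ exactly when $N^{j-1}$ divides $i$. Among any $N$ consecutive multiples of $N^{j-1}$ there is a multiple of $N^j$, and there the rank is greater than $j$. This gives the second assertion.
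\end{proof}

The clock is already of some interest on its own. For $k\ge2$ there are graphs of cop number $k$ on which $k$ cops need time of order $n^{k+1}$ (Brandt, Emek, Uitto and Wattenhofer \cite{BEUW}, and Kinnersley \cite{K2}). Bonato, P\'erez-Gim\'enez, Pra{\l}at and Reiniger \cite{BPPR} studied how the capture time falls as cops are added. We show that it can remain $n^{\Omega(k)}$ with almost $\sqrt n$ cops. This will not be needed later, but it shows in a simple case how the parameters are chosen.

\begin{theorem}\label{t:slow}
Let $k\ge1$ and $0<\eps\le1/4$. For infinitely many $n$ there is an $n$-vertex graph $G$ of diameter two with $c(G)\le k+1$, on which the robber can survive at least $n^{\eps k/2}$ turns of $\lfloor n^{1/2-\eps}\rfloor$ cops.
\end{theorem}
\begin{proof}
Let $A$ consist of $\top$, $\bot$ and the clock, with one letter of each of the ranks $1,\ldots,k$ and none of rank $k+1$. By Lemma~\ref{l:clock} we have $\tau(A)\le k$. By the same lemma, Speaker survives for $N^k-1$ rounds against any number of tokens by using the ranks $r_1,\ldots,r_{N^k-1}$.

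Let $t=\lceil1/(2\eps)\rceil$, so that $1/\eps\le2t+2\le2/\eps$, and let $M=N^t$. By Theorem~\ref{t:transfer}, the graph $G=H*A$ has $c(G)\le k+1$, and the robber survives $N^k$ turns of $M$ cops. For large $N$ we have $n\le111N^{2t}k^2(kN+2)\le N^{2t+2}$. Hence $M\ge n^{t/(2t+2)}\ge n^{1/2-\eps}$ and $N^k\ge n^{\eps k/2}$.
\end{proof}

\section{An automaton with a large gap}

We now turn a computation into an automaton, on which either a few tokens win or an enormous number lose.

Fix a language $L$ that is decidable in time $2^{O(m)}$ on words of length $m$. By a theorem of Chandra, Kozen and Stockmeyer \cite{CKS}, every such language is accepted by an alternating Turing machine that uses space $O(m)$. We use this in the following form.

The machine has a set $Q$ of states, one of which is accepting, a tape alphabet $\Gamma$, and a finite set $I$ of \textit{instructions}. An instruction requires a certain state and a certain symbol under the head. It writes a symbol, moves the head one step, and sets a new state. Each instruction has a \textit{colour}, $0$ or $1$, and no instruction requires the accepting state. There is one tape, with $\ell$ cells, and in the initial configuration it holds the input $x$ followed by blanks. An instruction is \textit{legal} in a configuration if its requirements are met and it keeps the head on the tape.

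Two players, Prover and Refuter, play from the initial configuration. In each round Refuter names a colour, and Prover must carry out a legal instruction of that colour. Prover wins if the accepting state is reached, and loses if he is stuck or play goes on forever. There is a constant $C_0\ge1$ such that, whenever $x$ has length $m\ge1$ and $\ell\ge C_0m$, Prover has a winning strategy if and only if $x\in L$. (To obtain this form, make every universal choice binary, give its two options different colours, and include every other instruction in both colours.)

This is a reachability game on $R=|Q|\ell|\Gamma|^\ell$ configurations. So if $x\in L$ then Prover can win within $R$ rounds, and if $x\notin L$ then Refuter has a strategy that prevents the accepting state from ever being reached.

The rough idea is that Speaker plays the part of Prover, some tokens check that his instructions are legal, and one more token plays Refuter by voting for a colour. The difficulty is that a large team can vote for both colours at once, and Speaker cannot obey them all. Following \cite{BDGGG}, we let him obey one voter while those who disagree wait. If he reaches the accepting state, then the voter he obeyed is eliminated, and the machine restarts. In our game, however, an eliminated token returns to $\top$ and can try again, and Speaker wins merely by playing forever. We deal with both points by using the clock. Voters may enter only at a deadline, and they win if they last until the next one.

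Let $k$ and $b$ be positive integers with $kb\ge C_0m$. We take $\ell=kb$, and cut the tape into $k$ blocks of $b$ cells. Fix an integer $\lambda$, depending only on the machine, such that $2^\ell(R+1)<2^{\lambda\ell}$ for all $\ell\ge1$. We set $N=2^{\lambda b}$, so that
\begin{equation}\label{e:time}
2^{kb}(R+1)\le N^k-1.
\end{equation}

A \textit{view} is a tuple $(j,q,h,y)$ with $1\le j\le k$, $q\in Q$, $1\le h\le\ell$ and $y\in\Gamma^b$. The \textit{$j$th view} of a configuration is the one in which $q$ is its state, $h$ is the position of its head, and $y$ is the content of its $j$th block. The view $(j,q,h,y)$ \textit{forbids} an instruction in each of three cases: the instruction requires a state other than $q$; it would move the head from $h$ off the tape; or $h$ lies in block $j$ and the instruction requires a symbol other than the one that $y$ shows there. If the view does not forbid the instruction, we \textit{update} it by changing $q$ and $h$ as instructed, and also changing $y$ if the cell written lies in block $j$.

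Note that an instruction is legal in a configuration if and only if none of its $k$ views forbids it. In that case the updated views are the views of the next configuration.

We can now define the automaton $A=A(x,k,b)$. It has a letter $\#$ of rank $k+1$. Its other letters are the pairs $(j,e)$, with $1\le j\le k$ and $e\in I\cup\{\checkmark\}$, and such a letter has rank $j$ and \textit{message} $e$. The message $\checkmark$ is to be thought of as `accept and restart'.

The states of $A$ are $\top$, $\bot$, the clock states for $k$ and $N$, all the views, and three \textit{voting states} $V_0$, $V_1$ and $W$. Besides the standard transitions and those of the clock, there are exactly the following.
\begin{enumerate}
\item[(T1)] On $\#$: from $\top$ to each of the $k$ views of the initial configuration.
\item[(T2)] On a message $e\in I$: from a view to $\bot$ if it forbids $e$, and otherwise to the updated view.
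\item[(T3)] On the message $\checkmark$: from a view $(j,q,h,y)$ to the $j$th view of the initial configuration if $q$ is accepting, and otherwise to $\bot$.
\item[(V1)] On $\#$: from $\top$ to $V_0$ and to $V_1$, and from each voting state to $\bot$.
\item[(V2)] On a message $e\in I$ of colour $\beta$: from $V_\beta$ to $V_0$ and to $V_1$, and from each of $V_{1-\beta}$ and $W$ to $W$.
\item[(V3)] On the message $\checkmark$: from $W$ to $V_0$ and to $V_1$.
\end{enumerate}
In particular, a token on a view must return to $\top$ on the letter $\#$, and a token on $V_0$ or $V_1$ must return to $\top$ on the message $\checkmark$. Counting letters and states, we have
\begin{equation}\label{e:size}
|\Sigma|\le(|I|+2)k\qquad\text{and}\qquad|S|=5+kN+k^2b|Q||\Gamma|^b\le2^{C_1b}k^2,
\end{equation}
where $C_1$ depends only on the machine.

\begin{theorem}\label{t:gap}
If $x\notin L$ then $\tau(A)\le2k+1$. If $x\in L$ then Speaker can survive forever on $A$ against any team of at most $2^{kb}$ tokens.
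\end{theorem}
\begin{proof}
We treat the two cases in turn.

\begin{claim}
If $x\notin L$, then $2k+1$ tokens win.
\end{claim}
\begin{proof}
We describe a strategy, and suppose for a contradiction that Speaker survives forever against it. We use $k$ tokens as in Lemma~\ref{l:clock}, so that the letter $\#$ must occur infinitely often. The other $k+1$ tokens wait on $\top$ until the first $\#$. We consider the play from there to the second $\#$.

On the first $\#$, we send $k$ of these tokens to the $k$ views of the initial configuration, and they then follow (T2) and (T3). As none of them reaches $\bot$, induction shows that they always hold the $k$ views of a configuration, that each instruction named is legal in it, and that $\checkmark$ is named only when it is accepting. So the messages describe a sequence of legal computations from the initial configuration. Each of these except the last ends in the accepting state and is followed by $\checkmark$.

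The remaining token is the voter. At the start of a computation it moves to $V_\beta$, where $\beta$ is the first colour named by Refuter's winning strategy. This is possible for the first computation by (V1). Whenever Speaker names an instruction of the colour that the voter has chosen, the voter uses (V2) to choose Refuter's next colour. If Speaker uses the other colour, the voter goes to $W$, and stays there for the rest of this computation.

When $\checkmark$ is named, the voter must be on $W$. Indeed, otherwise the computation just finished would be a play in which Refuter followed his winning strategy and yet the accepting state was reached. So by (V3) the voter can move to $V_0$ or $V_1$, as required for the next computation.

Thus the voter is still on a voting state when the second $\#$ is named. It then moves to $\bot$ by (V1), a contradiction.
\end{proof}

\begin{claim}
If $x\in L$, then Speaker survives forever against at most $2^{kb}$ tokens.
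\end{claim}
\begin{proof}
Speaker uses the ranks $r_0,r_1,r_2,\ldots$ of the ruler sequence. So the play splits into \textit{periods}, each consisting of $\#$ followed by $N^k-1$ letters whose messages he is free to choose. In each period he carries out one computation after another. Each starts from the initial configuration, follows a strategy with which Prover wins within $R$ rounds, and is followed by $\checkmark$. When the period ends, he abandons any computation in progress.

It remains to say which colours Speaker imagines Refuter to name. At the start of a computation the last letter was $\#$ or had message $\checkmark$, so no token is on $W$. If there is a token on $V_0$ or $V_1$, Speaker picks one and calls it the \textit{leader}. As long as the leader remains on $V_0$ or $V_1$, Speaker takes Refuter's next colour to be $\beta$ when the leader is on $V_\beta$. If there is no leader, or the leader has left these two states, he takes the colour to be $0$.

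There is no transition from $\top$ to $\bot$. So a token could arrive at $\bot$ only from a clock state, a view or a voting state. The first is excluded by Lemma~\ref{l:clock}.

A token can get onto the views only by (T1), at the start of a period, and if it is still there at the next $\#$ it must leave. By induction, any token on a view is therefore on a view of Speaker's current configuration. Speaker names only legal instructions, and names $\checkmark$ only in an accepting configuration. So no token arrives at $\bot$ from a view.

Finally, we show that the voting states are empty at the end of every period. Since they are empty before the first $\#$, this will exclude the last possibility. A token can get onto the voting states from elsewhere only on the letter $\#$. Consider a completed computation that has a leader. While the leader is on $V_\beta$, the next instruction has colour $\beta$, so the leader can move only to $V_0$, $V_1$ or $\top$. If it has not gone to $\top$ earlier, it must do so on the closing $\checkmark$. Hence every completed computation reduces the number of tokens on voting states, unless that number is already zero. A computation and its $\checkmark$ use at most $R+1$ letters, so by (\ref{e:time}) at least $2^{kb}$ computations are completed in each period. This is enough to remove all the tokens.
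\end{proof}

The two claims together prove Theorem~\ref{t:gap}.
\end{proof}

\section{The cop number cannot be approximated}

Putting the automaton of Section~4 into the graph of Section~2 gives the following reduction. All our hardness results come from it, by different choices of the parameters.

\begin{lemma}\label{l:reduction}
Let $L$ be decidable in time $2^{O(m)}$. There is a positive integer $C$ with the following property. Given a word $x$ of length $m\ge1$, and positive integers $k$, $b$ and $M$ with $kb\ge Cm$ and $M\le2^{kb}$, we can construct in time $O(n^C)$ an $n$-vertex graph $G$ of diameter two such that
\[
M^2\le n\le2^{Cb}k^4M^2,
\]
and such that $c(G)\le2k+2$ if $x\notin L$, while $c(G)>M$ if $x\in L$.
\end{lemma}
\begin{proof}
We take $C\ge C_0$, and let $G=H*A$, where $A=A(x,k,b)$ and $H$ is given by Lemma~\ref{l:base} for this $M$. The assertions about $c(G)$ follow from Theorems~\ref{t:transfer} and~\ref{t:gap}. We have $n=\nu|S|$, so by Lemma~\ref{l:base} and (\ref{e:size}) the bounds on $n$ hold if $C$ is large enough. The automaton can be written down in time polynomial in $|S|$ and $|\Sigma|$, and $H$ in time polynomial in $\nu$. All three of these numbers are at most $n$, so the time bound also holds if $C$ is large enough.
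\end{proof}

We start by taking $M$ to be polynomial in $m$.

\begin{theorem}\label{t:exptime}
Let $0<\eps<1/4$. It is EXPTIME-hard, under polynomial-time many-one reductions, to distinguish $n$-vertex graphs of diameter two with $c(G)\le n^\eps$ from those with $c(G)\ge n^{1/2-\eps}$.
\end{theorem}
\begin{proof}
By padding, there is an EXPTIME-complete language $L$ that is decidable in time $2^{O(m)}$. Fix an integer $t\ge2/\eps$, and apply Lemma~\ref{l:reduction} with $b=1$, $k=Cm$ and $M=k^t$. We may assume that $m$ is large, so that $M\le2^k$ and
\[
k^{2t}\le n\le2^Ck^{2t+4}\le k^{2t+5}.
\]
In particular, the construction takes time polynomial in $m$. If $x\notin L$, then $c(G)\le2k+2\le k^2\le n^{1/t}\le n^\eps$. If $x\in L$, then $c(G)>k^t\ge n^{t/(2t+5)}\ge n^{1/2-\eps}$.
\end{proof}

Applying this with $\eps/3$ in place of $\eps$, we see that approximating the cop number within a factor of $n^{1/2-\eps}$ is EXPTIME-hard.

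For the remaining two results we make $M$ exponentially large. By the time hierarchy theorem of Hartmanis and Stearns \cite{HS}, there is a language that is decidable in time $2^{O(m)}$ but not in time $O(2^m)$. From now on $L$ is such a language, and $C$ is its constant from Lemma~\ref{l:reduction}.

\begin{theorem}\label{t:ratio}
No polynomial-time algorithm approximates the cop number of $n$-vertex graphs of diameter two within a factor of $o(\sqrt n/\log^3n)$.
\end{theorem}
\begin{proof}
Suppose that some algorithm achieves a factor $\rho(n)=o(\sqrt n/\log^3n)$ in time $O(n^a)$, where we may assume that $a$ is an integer with $a\ge C$. Given $x$, apply Lemma~\ref{l:reduction} with $b=1$, $k=Cm$ and $M=2^{\lceil m/(3a)\rceil}$. Then $n=O(m^42^{2m/(3a)})=O(2^{m/a})$. So we can construct $G$ and run the algorithm on it in time $O(2^m)$.

Since $n\ge M^2$, we have $k=O(\log n)$. Therefore
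\[
\frac M{2k+2}\ge\frac{\sqrt n}{2^{C/2}k^2(2k+2)}=\Omega\left(\frac{\sqrt n}{\log^3n}\right),
\]
which exceeds $\rho(n)$ once $m$ is large. The output is then at most $\rho(n)(2k+2)<M$ if $x\notin L$, and greater than $M$ if $x\in L$. Thus $L$ is decidable in time $O(2^m)$, a contradiction.
\end{proof}

Recall that $1\le c(G)\le\sqrt{2n}$ for every graph of diameter two \cite{W}. So always answering $\lfloor\sqrt{2n}\rfloor$ achieves a factor of $\sqrt{2n}$, and Theorem~\ref{t:ratio} is sharp apart from the logarithms. More generally, Erde \cite{E} shows that graphs of polylogarithmic diameter have cop number at most $\sqrt n$ times a power of $\log n$. So the best approximation factor is $n^{1/2+o(1)}$ for these graphs too.

Lastly, we keep the number of blocks fixed and let their length grow.

\begin{theorem}\label{t:fixed}
For every $0<\eps<1/2$ there is a $\gamma>0$ such that the following holds for every sufficiently large integer $\kappa$. No algorithm running in time $O(n^{\gamma\kappa})$ distinguishes $n$-vertex graphs of diameter two with $c(G)\le\kappa$ from those with $c(G)\ge n^{1/2-\eps}$.
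\end{theorem}
\begin{proof}
Fix an integer $t\ge(C+1)/\eps$, and let $B=2t+C+1$ and $\gamma=1/(3BC)$. Let $k=\lfloor\kappa/2\rfloor-1$, and suppose that $\kappa$ is large enough that $k\ge BC^2$. Then $k\ge t$ and $2k+2\le\kappa\le3k$.

Given $x$, apply Lemma~\ref{l:reduction} with this $k$, with $b=\lceil Cm/k\rceil$ and with $M=2^{tb}$. For large $m$ we have $k^4\le2^b$, and so $n\le2^{Bb}$. If $x\notin L$, then $c(G)\le\kappa$. If $x\in L$, then $c(G)>M\ge n^{t/B}\ge n^{1/2-\eps}$, because $1/2-t/B=(C+1)/(2B)<\eps$.

Now $n=O(2^{BCm/k})$, so constructing $G$ takes time $O(2^{BC^2m/k})=O(2^m)$. An algorithm as in the statement would take a further time $O(n^{3\gamma k})=O(2^m)$. Again this would decide $L$ in time $O(2^m)$, which is impossible.
\end{proof}

In particular, there are no functions $f$ and $g$ such that $c(G)\le\kappa$ can be distinguished from $c(G)>g(\kappa)$ in time $f(\kappa)n^{O(1)}$. In other words, the cop number has no fixed-parameter approximation of any quality.

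\section{Open Problems}

For graphs of diameter two, only the logarithms remain. For any fixed $k$ we can test in polynomial time whether $c(G)\le k$, and so achieve a factor of $\sqrt{2n}/k$. We do not know how to gain more than a constant in this way.

\begin{question}
Can the cop number of graphs of diameter two be approximated in polynomial time within a factor of $o(\sqrt n)$?
\end{question}

Our graphs have large degrees. This matters both for the valve and for the robber, who has to avoid all the cops in a single step.

\begin{question}
Is the cop number hard to approximate within some power of $n$ on graphs of maximum degree three?
\end{question}

Finally, the constant $\gamma$ in our proof of Theorem~\ref{t:fixed} is of order $\eps$. The reason is that, as the gap widens, more of the graph is spent on $H$ and less on the automaton. It would be interesting to know whether this loss is real.

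\begin{question}
Can $\gamma$ in Theorem~\ref{t:fixed} be chosen independently of $\eps$?
\end{question}

\end{document}
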